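\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Kreiss' theorem in domains with corners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L=\partial_t+\sum A_k\partial_k$ be a hyperbolic system with constant coefficients on a convex polyhedron, for instance a quarter space, with a boundary condition $Bu=g$ on each face. We assume that the faces are non-characteristic and that the symbol has a smooth symmetrizer. The system need not be symmetric. We prove that the boundary value problem is strongly well posed, with no loss of derivatives, if and only if Kreiss' inequality
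\[
\|u\|_{L^2({\rm boundary})}\le K\,\|Bu\|_{L^2({\rm boundary})}
\]
holds, uniformly in the frequency, for finite sums of decaying exponential solutions of the problem and of its adjoint. This answers a question that goes back to Osher's work of 1973. We also treat initial data in $L^2$, and we show that the half-space condition alone is sufficient at convex corners which are flat enough.
\end{abstract}

\section{Introduction and the main results}

Let $A_1,\dots,A_d$ be complex $N\times N$ matrices and $A(\xi)=\sum_k\xi_kA_k$. On a domain $\Omega$ of $\R^d$ consider the problem
\begin{equation}\label{bvp}
Lu:=\partial_tu+\sum_{k=1}^dA_k\partial_ku=f\ \text{ in }\R\times\Omega,\qquad Bu=g\ \text{ on }\R\times\partial\Omega .
\end{equation}
Set $L^2_\gamma=e^{\gamma t}L^2$, with norm $\|\cdot\|_\gamma$ on $\R\times\Omega$ and $\|\cdot\|_{\gamma,\partial}$ on $\R\times\partial\Omega$. Fix $\gamma_0\ge0$. The problem is \emph{strongly well posed} if, for all $\gamma>\gamma_0$ and $f,g\in L^2_\gamma$, it has exactly one solution $u\in L^2_\gamma$ with trace in $L^2_\gamma$, and
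\begin{equation}\label{max}
\gamma\|u\|_\gamma^2+\|u\|_{\gamma,\partial}^2\le C\Big(\frac1\gamma\|Lu\|_\gamma^2+\|Bu\|_{\gamma,\partial}^2\Big)
\end{equation}
with $C$ independent of $\gamma$. In a half-space this property is decided by the exponential solutions. The theorem below is due to H.-O.~Kreiss \cite{Kr} for strictly hyperbolic systems. For constant multiplicities see G.~M\'etivier \cite{Me00} and \cite[Chapters 4 and 5]{BS}.

\begin{theorem}\label{thm-K}
Suppose that the $A_k$ are real, that $A(\xi)$ is diagonalizable with real eigenvalues of constant multiplicity for $\xi\in\R^d\setminus\{0\}$, and that $A_1$ is invertible. Let $B$ be an $r\times N$ matrix. Then \eqref{bvp} is strongly well posed in $\{x_1>0\}$ if and only if $B$ maps the stable subspace of
\[
G(s,\omega)=-A_1^{-1}\big(s+iA(0,\omega)\big),\qquad \re s>0,\ \omega\in\R^{d-1},
\]
bijectively onto $\C^r$, with an inverse bounded uniformly in $(s,\omega)$.
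\end{theorem}

This is the uniform Kreiss--Lopatinskii condition. S.~Osher \cite{Os1} took up the same question in a quarter space. There it is not enough to impose the condition on each face, since a wave can be amplified by repeated reflections; see \cite{Os2} and L.~Sarason and J.A.~Smoller \cite{SS}. Osher introduced an additional condition at the corner. It gives uniqueness and an a priori estimate, but the estimate loses derivatives. Later results without loss concern particular equations, or symmetric systems with dissipative boundary conditions; see M.~Taniguchi \cite{Ta}, A.~Huang and R.~Temam \cite{HT}, and L.~Halpern and J.~Rauch \cite{HR}. As far as we know, the problem of finding the analogue of Theorem \ref{thm-K} at a corner has remained open. We refer to A.~Benoit \cite{Be} for a discussion.

In this paper we prove such an analogue, for corners of any codimension. We begin with the setting. Let
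\[
\Omega=P\times\R^{d-m},
\]
where $P$ is a non-empty open convex polyhedron of $\R^m$ which contains no line. Up to a rotation, every convex polyhedron other than $\R^d$ has this form. The quarter space is the case $P=(0,\infty)^2$. We denote the points of $\Omega$ by $(x,y)$, the faces of $P$ by $F_1,\dots,F_J$ and their inward unit normals by $n_j$. For $z\in\C^m$ we write $A(z)=A(z,0)$. Our assumptions are the following.
\begin{itemize}
\item[(H1)] There is a $C^\infty$ function $S$ on $\R^d\setminus\{0\}$, homogeneous of degree $0$, such that $S(\xi)$ is Hermitian positive definite and $S(\xi)A(\xi)$ is Hermitian.
\item[(H2)] The matrices $A(n_j)$ are invertible.
\end{itemize}
Assumption (H1) holds for symmetric systems, whatever their multiplicities. It also holds for the systems of Theorem \ref{thm-K}, with $S=\sum_k\Pi_k^*\Pi_k$, where the $\Pi_k$ are the spectral projections of $A(\xi)$.

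On $F_j$ the boundary operator $B$ is a surjective matrix $B_j:\C^N\to\C^{r_j}$. The \emph{adjoint problem} is the problem \eqref{bvp} with coefficients $-A_k^*$ and with surjective matrices $B_j^\sharp$ such that
\[
\ker B_j^\sharp=\big(A(n_j)\ker B_j\big)^\perp .
\]
It satisfies (H2), and (H1) with the symmetrizer $S^{-1}$. Its own adjoint is the original problem.

A \emph{frequency} is a pair $\zeta=(s,\eta)\in\C\times\R^{d-m}$ with $\gamma=\re s>\gamma_0$. The Fourier--Laplace transform in $(t,y)$ turns $L$ into
\[
L_\zeta=s+iA(0,\eta)+\sum_{k=1}^mA_k\partial_k,
\]
whose symbol is $L_\zeta(z)=s+A(z,i\eta)$. Let $\Gamma$ be the cone of those $a\in\R^m$ for which $a\cdot x\ge c|x|-C$ on $P$ with some $c,C>0$. It contains $\sum_jn_j$. A \emph{mode} is a function
\[
e^{-z\cdot x}w\qquad\text{with}\quad \re z\in\Gamma,\quad L_\zeta(-z)w=0 .
\]
We denote by $\M_\zeta$ the space of finite sums of modes and by $\|\cdot\|_\partial$ the norm of $L^2(\partial P)$. We shall use two conditions.
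\begin{itemize}
\item[(K)] There is a constant $K$ such that $\|u\|_\partial\le K\|Bu\|_\partial$ for every frequency $\zeta$ and every $u\in\M_\zeta$.
\item[(D)] For at least one frequency $\zeta$, the space $B\M_\zeta$ is dense in $\mathcal G:=\bigoplus_jL^2(F_j,\C^{r_j})$.
\end{itemize}
In a half-space, (K) is the uniform bound of Theorem \ref{thm-K} and (D) says that there are not too many boundary conditions. Here is the first main result.

\begin{theorem}\label{thm-main}
Suppose (H1) and (H2). Condition (K) holds if and only if \eqref{max} holds for all $\gamma>\gamma_0$ and all $u\in L^2_\gamma$ such that $Lu$ and the trace of $u$ are in $L^2_\gamma$. Moreover, the following assertions are equivalent.
\begin{itemize}
\item[(a)] The problem \eqref{bvp} is strongly well posed.
\item[(b)] Conditions (K) and (D) hold.
\item[(c)] Condition (K) holds for the problem and for its adjoint.
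\end{itemize}
\end{theorem}

Condition (K) involves only the complex characteristic variety and the matrices $B_j$. In the quarter space, with $F_j\subset\{x_j=0\}$, it says that the matrices of Pick type
\begin{equation}\label{pick}
\left[\frac{\langle(K^2B_1^*B_1-I)w^a,w^b\rangle}{z_2^a+\overline{z_2^b}}+\frac{\langle(K^2B_2^*B_2-I)w^a,w^b\rangle}{z_1^a+\overline{z_1^b}}\right]_{a,b}
\end{equation}
are positive semi-definite, for all finite families with $\re z_1^a>0$, $\re z_2^a>0$ and $L_\zeta(-z^a)w^a=0$. Matrices of all sizes occur, so this is not a finite test.

The main difficulty is that (K) concerns only boundary values of very special solutions, and a non-symmetric system has no local energy identity. We extend $u$ by zero and use the energy defined by the Fourier multiplier $S(D)$. The boundary terms then contain the trace of a non-local expression in $u$. We show that this trace is controlled by $Lu$ and by the trace of $u$, uniformly in the frequency. The interaction between two faces is estimated by Hilbert's inequality, and no analysis of glancing or reflected rays is needed. The same estimate gives Green's formula for weak solutions. Duality with the adjoint system then shows that modes are dense among the homogeneous solutions, and it provides a right inverse of $L_\zeta$ without loss.

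Several of these steps have antecedents. In a half-space, an energy balance based on $S(D)$ is used by M\'etivier \cite{Me17}. Reducing \eqref{max} to homogeneous solutions by subtracting a good particular solution is the method of O.~Gu\`es, G.~M\'etivier, M.~Williams and K.~Zumbrun \cite{GMWZ} for symmetric systems in a half-space. Approximation by exponentials through division of Laplace transforms goes back to B.~Malgrange \cite{Ma}. For one-sided mollifiers and weak solutions at corners see L.~Sarason \cite{Sa}.

Our second result concerns initial data. In a half-space it is due to J.~Rauch \cite{Ra}; see also \cite{Me17}.

\begin{theorem}\label{thm-sg}
Suppose (H1), (H2) and one of the assertions (a), (b), (c). Let $\gamma>\gamma_0$, $u_0\in L^2(\Omega)$, and let $f,g\in L^2_\gamma$ be given for $t>0$. Then the problem $Lu=f$, $Bu=g$, $u(0)=u_0$ has a unique solution $u\in C([0,\infty),L^2(\Omega))\cap L^2_\gamma$ with trace in $L^2_\gamma$, and
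\[
\sup_{t\ge0}e^{-2\gamma t}\|u(t)\|^2+\gamma\|u\|_\gamma^2+\|u\|_{\gamma,\partial}^2
\le C\Big(\|u_0\|^2+\frac1\gamma\|f\|_\gamma^2+\|g\|_{\gamma,\partial}^2\Big).
\]
\end{theorem}

Finally, we verify (K) for a general class of problems which need be neither symmetric nor dissipative.

\begin{theorem}\label{thm-flat}
Let $L$ be as in Theorem \ref{thm-K} and let $B$ satisfy the uniform Kreiss--Lopatinskii condition in $\{x_1>0\}$. Let $h$ be a maximum of finitely many affine functions on $\R^{m-1}$, whose epigraph contains no line. There exists $\delta_0>0$ such that the problem on
\[
\{x_1>\delta\,h(x_2,\dots,x_m)\}\times\R^{d-m}
\]
is strongly well posed, with $\gamma_0=0$, whenever $0<\delta\le\delta_0$ and $|B_j-B|\le\delta_0$ for all $j$.
\end{theorem}

A class of non-symmetrizable problems with arbitrary angles is given in the last section. We do not treat variable coefficients, characteristic faces or reentrant corners.

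\medskip
We write $\langle\cdot,\cdot\rangle$ for the scalar product of $\C^N$, and $(\cdot,\cdot)$ and $\|\cdot\|$ for the scalar product and the norm of $L^2$. The total variation of a measure $\phi$ is $|\phi|$. Constants $c,C$ may change from line to line and never depend on the frequency.

\section{Proof of Theorem \ref{thm-main}}

We may assume that $S$ is even, since $\frac12(S(\xi)+S(-\xi))$ is again a symmetrizer. For $\xi\in\R^m$ with $(\xi,\eta)\ne0$ we have
\begin{equation}\label{sym}
\re\langle L_\zeta(i\xi)w,S(\xi,\eta)w\rangle=\gamma\langle S(\xi,\eta)w,w\rangle .
\end{equation}
In particular $|L_\zeta(i\xi)^{-1}|\le C/\gamma$. We set $\lambda=(|s|^2+|\eta|^2)^{1/2}$, so that $\lambda\ge\gamma$.

For $\C^N$-valued $f\in L^2(P)$ and $g\in L^2(\partial P)$ put
\[
H_{f,g}=f\one_P+A(n)g\,d\sigma\in H^{-1}(\R^m),
\]
where $\sigma$ is the surface measure of $\partial P$ and $n=n_j$ on $F_j$. Let $\W$ be the space of all $u\in L^2(P)$ whose extension by zero $U$ satisfies
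\begin{equation}\label{jump}
L_\zeta U=H_{f,g}
\end{equation}
for some $f$ and $g$. Then $f=L_\zeta u$ and $g$ is the trace of $u$, which we also denote by $u$. Equivalently, $u$, $L_\zeta u$ and the distributional traces of $u$ on the open faces are square integrable. Indeed, in that case the difference of the two sides of \eqref{jump} is in $H^{-1}$ and is supported in finitely many affine subspaces of codimension two, so it vanishes. The same observation applies to the traces in \eqref{bvp}.

The space $\W$ does not depend on $\zeta$. It is a Hilbert space for the norm given by $\|u\|^2+\|\sum_{k\le m}A_k\partial_ku\|^2+\|u\|_\partial^2$. The formal adjoint $L_\zeta^*$ is the operator of the adjoint problem at the frequency $(\bar s,\eta)$. We denote the corresponding spaces by $\W^\sharp$ and $\M_\zeta^\sharp$. Everything we prove for $L_\zeta$ applies to $L_\zeta^*$. We also set
\[
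[g,h]=\int_{\partial P}\langle A(n)g,h\rangle\,d\sigma .
\]

We shall work with one face at a time. Orthonormal coordinates $x=(x_1,x')$ are \emph{adapted} to a face if this face lies in $\{x_1=0\}$ and $P\subset\{x_1>0\}$. They exist because $P$ is convex. In such coordinates $A_1$ is invertible, and we put
\[
\Lambda=\Lambda(\xi')=(\lambda^2+|\xi'|^2)^{1/2}.
\]

\begin{lemma}\label{lem-slice}
In adapted coordinates, let $\phi_{\xi'}$ be the Fourier transform of $H_{f,g}$ with respect to $x'$. For a.e.\ $\xi'$ it is a measure on $[0,\infty)$, equal to an $L^2$ function plus at most two point masses. Moreover,
\begin{equation}\label{slice}
\int\Big(\int\frac{d|\phi_{\xi'}|(x_1)}{1+\Lambda x_1}\Big)^2d\xi'\le C\Big(\frac1\lambda\|f\|^2+\|g\|_\partial^2\Big).
\end{equation}
\end{lemma}

\begin{proof}
The contribution of $f$ is estimated by the Cauchy--Schwarz inequality and Plancherel's theorem, since $\int_0^\infty(1+\Lambda x_1)^{-2}dx_1\le1/\lambda$. A face parallel to $\{x_1=0\}$ gives a point mass, to which Plancherel's theorem applies directly.

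Any other face lies, after a rotation of $x'=(x_2,x'')$, in a hyperplane $x_2=\alpha x_1+\beta$. Its contribution to $\phi_{\xi'}$ is a function $e^{-i\xi_2(\alpha x_1+\beta)}\psi(x_1,\xi'')$ with
\begin{equation}\label{tilt}
\iint|\psi|^2\,dx_1\,d\xi''\le C(1+|\alpha|)\,\|g\|_\partial^2 .
\end{equation}
We have $\Lambda\ge|\xi_2|$, and
\[
\int_\R\Big(\int_0^\infty\frac{|\psi(x_1,\xi'')|}{1+|\xi_2|x_1}\,dx_1\Big)^2d\xi_2\le2\pi^2\int_0^\infty|\psi(x_1,\xi'')|^2dx_1 .
\]
This is Hilbert's inequality for the kernel $(x_1+y)^{-1}$, after the substitution $y=1/|\xi_2|$. It remains to integrate in $\xi''$.
\end{proof}

The point of the next lemma is that the eigenvalues of $M$ may be arbitrarily close to each other and to the imaginary axis.

\begin{lemma}\label{lem-ode}
Let $M$ be an $N\times N$ matrix with $|M|\le C_0$. Let $\phi$ be the sum of a function in $L^2(0,\infty)$ and of finitely many point masses in $[0,\infty)$. Suppose that $w\in L^2(\R)$ vanishes on $(-\infty,0)$ and $w'+Mw=\phi$. If $k$ is a measurable matrix function with $|k(x)|\le(1+x)^{-N-1}$, then
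\[
\Big|\int_0^\infty k\,w\,dx\Big|\le C\int\frac{d|\phi|(x)}{1+x},
\]
where $C$ depends only on $N$ and $C_0$.
\end{lemma}

\begin{proof}
It suffices to find a locally absolutely continuous $\psi$ with $-\psi'+\psi M=k$ and $|\psi(x)|\le C(1+x)^{-1}$. Indeed, $w$ tends to $0$ at infinity, and an integration by parts gives $\int kw\,dx=\int\psi\,d\phi$.

Consider first the equation $-\psi'+\mu\psi=k$ with $\mu\in\C$ and $|k(x)|\le(1+x)^{-q}$, $q\ge2$. Put $X=\infty$ if $\re\mu\ge0$, and $X=-1/\re\mu$ otherwise. A solution is
\[
\psi(x)=\int_x^Xe^{\mu(x-y)}k(y)\,dy .
\]
For $x\le X$ the exponential has modulus at most $e$, so $|\psi(x)|\le e(1+x)^{1-q}$. For $X\le y\le x$ we have $\frac{1+x}{1+y}\le1+\frac{x-y}X$. Hence, for $x>X$,
\[
|\psi(x)|\le(1+x)^{-q}\int_0^\infty e^{-v/X}\Big(1+\frac vX\Big)^qdv\le C_q(1+x)^{1-q}.
\]
Thus one power of decay is lost, uniformly in $\mu$.

After a unitary change of basis, $M$ is upper triangular. The columns of $\psi$ must then satisfy $-\psi_b'+M_{bb}\psi_b=k_b-\sum_{a<b}M_{ab}\psi_a$. Solving these equations successively gives $|\psi_b(x)|\le C(1+x)^{b-N-1}$ for $b=1,\dots,N$.
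\end{proof}

We come to the trace estimate on which the rest of the proof is based. For a matrix function $b$, homogeneous of degree $0$ on $\R^d\setminus\{0\}$, let $\|b\|_*$ be its $C^{N+1}$ norm on the unit sphere.

\begin{lemma}\label{lem-trace}
Let $b$ be smooth, even and homogeneous of degree $0$, and let $\varphi$ be a scalar Schwartz function on $\R^m$. Suppose that $U\in H^{-1}(\R^m)$ is supported in $\overline P$ and satisfies \eqref{jump}. Then, for $0<\eps\le1/\lambda$,
\[
\big\|\varphi(\eps D)\,b(D,\eta)\,U\big\|_\partial\le C\,\|b\|_*\big(\lambda^{-1/2}\|f\|+\|g\|_\partial\big).
\]
The constant depends only on $\varphi$, $P$, $N$, $d$ and on bounds for $|A_k|$ and $|A(n_j)^{-1}|$.
\end{lemma}

\begin{proof}
Assume $\|b\|_*=1$, fix a face and use adapted coordinates. For fixed $\xi'$ write
\[
\ell(\xi_1):=L_\zeta(i\xi)=A_1(i\xi_1+M),\qquad|M|\le C_0\Lambda .
\]
Let $\phi=\phi_{\xi'}$, and let $w$ be the Fourier transform of $U$ in $x'$, taken at $\xi'$. Then $\hat w=\ell^{-1}\hat\phi$, where $\ell^{-1}\in L^2\cap L^\infty$ and $\hat\phi\in L^2+L^\infty$. So for a.e.\ $\xi'$ the function $w$ is in $L^2(\R)$, vanishes on $(-\infty,0)$ and solves $w'+Mw=A_1^{-1}\phi$. By Plancherel's theorem and Lemma \ref{lem-slice}, it is enough to prove
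\begin{equation}\label{fibre}
\Big|\int_\R\varphi(\eps\xi)\,b(\xi,\eta)\,\hat w(\xi_1)\,d\xi_1\Big|\le C\int\frac{d|\phi|(x_1)}{1+\Lambda x_1}.
\end{equation}

We dilate $x_1$ by the factor $\Lambda$, and write $s$ for $s/\Lambda$ and $\omega=(\xi',\eta)/\Lambda$. This reduces \eqref{fibre} to the case $\Lambda=1$, with $|s|^2+|\omega|^2=1$ and with the symbol
\[
a(\xi_1)=\vartheta(\xi_1)\,b(\xi_1,\omega),\qquad\vartheta(\xi_1)=\varphi(\eps\Lambda\xi_1,\eps\xi').
\]
Since $\eps\Lambda\le1+\eps|\xi'|$ and $\varphi$ is a Schwartz function, each derivative of $\vartheta$ is bounded uniformly in the parameters. So are the total variation of $\vartheta$ and the $L^1$ norm of its Fourier transform.

Choose $c_0>0$ so small that $|\ell^{-1}|\le C$ when $|\omega|<c_0$ and $|\xi_1|\le2c_0$. This is possible because $|s|$ is then close to $1$. We use one of two fixed cut-off functions $\chi\in C_c^\infty(\R)$. If $|\omega|\ge c_0$, then $\chi=1$ for $|\xi_1|\le2C_0+1$. If $|\omega|<c_0$, then $\chi=1$ for $2c_0\le|\xi_1|\le2C_0+1$ and $\chi=0$ for $|\xi_1|\le c_0$. In both cases $\chi a$ is bounded in $C^{N+1}$, and
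\begin{equation}\label{ell}
|\ell(\xi_1)^{-1}|\le C(1+|\xi_1|)^{-1}\quad\text{on the support of }1-\chi .
\end{equation}

The Fourier transform $k$ of $\chi a$ is $O((1+|x|)^{-N-1})$, and $\int\chi a\hat w=\int kw$. Lemma \ref{lem-ode} gives the required bound for this part.

The other part is $\int q\hat\phi=\int\hat q\,d\phi$, where $q=(1-\chi)a\ell^{-1}$. We show that $|\hat q(x)|\le C(1+|x|)^{-1}$. As $\xi_1$ runs over $\R$, the direction of $(\xi_1,\omega)$ runs over half a great circle; if $\omega=0$, then $b(\xi_1,\omega)$ is constant. Thus $b(\cdot,\omega)$ has uniformly bounded variation. By \eqref{ell} the same is true of $q$, and so $|x\hat q(x)|\le C$. Next, since $b$ is even, $b(\xi_1,\omega)=b(e_1)+O(1/|\xi_1|)$ both at $+\infty$ and at $-\infty$. Therefore
\[
q(\xi_1)=\frac{\vartheta(\xi_1)}{1+i\xi_1}\,b(e_1)A_1^{-1}+O\big((1+|\xi_1|)^{-2}\big).
\]
The Fourier transform of $(1+i\xi_1)^{-1}$ is bounded, and that of $\vartheta$ is bounded in $L^1$. Hence $|\hat q|\le C$, and \eqref{fibre} follows.
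\end{proof}

\begin{lemma}\label{lem-energy}
1) If $U\in H^{-1}(\R^m)$ is supported in $\overline P$ and satisfies \eqref{jump}, then $U\in L^2$ and
\begin{equation}\label{energy}
\gamma\|U\|^2\le C\Big(\frac1\gamma\|f\|^2+\|g\|_\partial^2\Big).
\end{equation}
2) For $u\in\W$ and $v\in\W^\sharp$,
\begin{equation}\label{green}
(L_\zeta u,v)+[u,v]=(u,L_\zeta^*v).
\end{equation}
\end{lemma}

\begin{proof}
1) Take $\varphi(\xi)=e^{-|\xi|^2}$, $V_\eps=\varphi(\eps D)S(D,\eta)U$ and $E_\eps=(U,V_\eps)\ge0$. By \eqref{sym},
\begin{equation}\label{balance}
\gamma E_\eps=\re(f,V_\eps)+\re[g,V_\eps].
\end{equation}
We have $\|V_\eps\|^2\le CE_\eps$. By Lemma \ref{lem-trace} and $\lambda\ge\gamma$, it follows that $\gamma E_\eps$ is bounded by the right hand side of \eqref{energy}. We let $\eps\to0$ and use monotone convergence.

2) By \eqref{jump}, the formula holds when $v$ is the restriction of a function in $H^1(\R^m)$. So it suffices to show that such restrictions are dense in $\W^\sharp$. We write the proof for $\W$.

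After a cut-off at infinity and a partition of unity, we may assume that $u\in\W$ is supported in a ball centred at some $x_0\in\overline P$, and that in the double ball $P$ coincides with $x_0+\mathcal C$ for an open convex cone $\mathcal C$. Take a mollifier $\rho\in C_c^\infty(-\mathcal C)$ and put $u_\eps=\rho_\eps*U$. For small $\eps$ the convolution of $\rho_\eps$ with the boundary term of \eqref{jump} vanishes in $P$. Hence $u_\eps\to u$ and $L_\zeta u_\eps\to L_\zeta u$ in $L^2(P)$. By Lemma \ref{lem-trace} with $b=I$, the norms $\|u_\eps\|_\partial$ are bounded. Thus $u_\eps\to u$ weakly in $\W$. This is enough, since a closed subspace is weakly closed.
\end{proof}

In order to use pure exponentials only, we set aside some exceptional frequencies. Let $p(\tau,\xi)$ be the product of the distinct irreducible factors of the polynomial $\det(\tau+A(\xi))$ on $\C^{1+d}$. For real $\xi$ the matrix $A(\xi)$ is diagonalizable by (H1), so $p(-A(\xi),\xi)=0$. This identity extends to complex $\xi$. Consequently there is a polynomial matrix $Q$ such that
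\begin{equation}\label{Q}
Q(\tau,\xi)\,(\tau+A(\xi))=p(\tau,\xi)\,I .
\end{equation}
The polynomial $p$ is homogeneous, and $p(0,n_j)\ne0$ by (H2). So $t\mapsto p(\tau,\xi+tn_j)$ has a constant leading coefficient. Since $p$ has no repeated factor, the discriminant $\Delta_j(\tau,\xi)$ of this polynomial in $t$ is not identically zero. We call $\zeta$ \emph{regular} if none of the polynomials $z\mapsto\Delta_j(s,z,i\eta)$ vanishes identically, and if the same is true for the adjoint system at $(\bar s,\eta)$. Regular frequencies are dense.

\begin{lemma}\label{lem-range}
Let $\zeta$ be regular, $f\in L^2(P)$ and $g\in L^2(\partial P)$. Suppose that $(f,v)+[g,v]=0$ for all $v\in\M_\zeta^\sharp$. Then there exists $u\in\W$ with trace $g$ such that $L_\zeta u=f$.
\end{lemma}

\begin{proof}
Let $H=H_{f,g}$, and let $U\in H^{-1}(\R^m)$ be the solution of $L_\zeta U=H$ given by the multiplier $L_\zeta(i\xi)^{-1}$. By Lemma \ref{lem-energy} we only have to show that $U$ is supported in $\overline P$. Since $P$ is an intersection of half-spaces, it is enough to show that $U$ vanishes for $x_1<0$ in the coordinates adapted to any face.

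We abbreviate $p(s,z,i\eta)$ and $Q(s,z,i\eta)$ to $p(z)$ and $Q(z)$. For $\re z\in\Gamma$ let $\widetilde H(z)=\int e^{-z\cdot x}\,dH(x)$. The adjoint modes are the functions $e^{-\bar z\cdot x}w$ with $L_\zeta(z)^*w=0$. So the assumption says that $\widetilde H(z)$ lies in the range of $L_\zeta(z)$. By \eqref{Q},
\begin{equation}\label{vanish}
Q(z)\widetilde H(z)=0\qquad\text{if }\re z\in\Gamma\text{ and }p(z)=0 .
\end{equation}

For $\re t>0$ put $\Phi(t,\xi')=\int e^{-tx_1}d\phi_{\xi'}(x_1)$. Fix $a\in\Gamma$. As $\kappa\downarrow0$, the functions $e^{-\kappa a\cdot x}f$ and $e^{-\kappa a\cdot x}g$ converge to $f$ and $g$ in $L^2$. We apply \eqref{slice} to the differences. Along a sequence $\kappa\downarrow0$ we obtain, for a.e.\ $\xi'$,
\[
\widetilde H\big((t,i\xi')+\kappa a\big)\to\Phi(t,\xi')\quad\text{locally uniformly for }\re t>0 .
\]
Here $(\re t)e_1+\kappa a\in\Gamma$, because $x_1>0$ on $P$. Each root of $t\mapsto p(t,i\xi')$ is a limit of roots of $t\mapsto p((t,i\xi')+\kappa a)$. Hence \eqref{vanish} shows that $Q(t,i\xi')\Phi(t,\xi')$ vanishes at each root with $\re t>0$.

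For a.e.\ $\xi'$ these roots are simple, since $\zeta$ is regular. Therefore
\[
t\mapsto L_\zeta(t,i\xi')^{-1}\Phi(t,\xi')=\frac{Q(t,i\xi')\Phi(t,\xi')}{p(t,i\xi')}
\]
is holomorphic for $\re t>0$. There is no root on the imaginary axis, $L_\zeta(t,i\xi')^{-1}=O(1/|t|)$ at infinity, and $\Phi(\cdot,\xi')$ is the sum of a bounded function and of a function in the Hardy space $H^2$. So the function above is in $H^2$. By the Paley--Wiener theorem, the Fourier transform of $U$ in $x'$ vanishes for $x_1<0$.
\end{proof}

\begin{lemma}\label{lem-dual}
Let $\zeta$ be regular.

1) If $u\in\W$ and $L_\zeta u=0$, then the trace of $u$ is a limit in $L^2(\partial P)$ of traces of elements of $\M_\zeta$.

2) For every $f\in L^2(P)$ there exists $u\in\W$, depending linearly on $f$, such that $L_\zeta u=f$ and $\gamma\|u\|^2+\|u\|_\partial^2\le C\gamma^{-1}\|f\|^2$.
\end{lemma}

\begin{proof}
1) By (H2), every continuous linear form on $L^2(\partial P)$ can be written $[\,\cdot\,,h]$. Suppose that it vanishes on $\M_\zeta$. By Lemma \ref{lem-range} for the adjoint system, $h$ is the trace of some $v\in\W^\sharp$ with $L_\zeta^*v=0$. Then $[u,h]=0$ by \eqref{green}.

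2) For $v\in\M_\zeta^\sharp$, the estimate \eqref{energy} for the adjoint system gives
\[
|(f,v)|\le C\gamma^{-1/2}\|f\|\,\|v\|_\partial .
\]
By the Riesz representation theorem there exists $g$, linear in $f$, with $\|g\|_\partial\le C\gamma^{-1/2}\|f\|$ and $[g,v]=-(f,v)$ for all $v\in\M_\zeta^\sharp$. We conclude by Lemma \ref{lem-range} and \eqref{energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Suppose (K). Let $\zeta$ be regular and $u\in\W$. Let $u_1$ be the solution of $L_\zeta u_1=L_\zeta u$ given by Lemma \ref{lem-dual}. By the first part of that lemma, $\|u-u_1\|_\partial\le K\|B(u-u_1)\|_\partial$. Together with the bound for $u_1$ and with \eqref{energy}, this gives
\begin{equation}\label{res}
\gamma\|u\|^2+\|u\|_\partial^2\le C(1+K)^2\Big(\frac1\gamma\|L_\zeta u\|^2+\|Bu\|_\partial^2\Big),\qquad u\in\W .
\end{equation}
For fixed $u$ both sides are continuous in $\zeta$. So \eqref{res} holds at every frequency, and \eqref{max} follows by Plancherel's theorem.

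Conversely, apply \eqref{max} to a function whose Fourier--Laplace transform is $\beta(\operatorname{Im}s,\eta)\,u(x)$, where $u\in\W$ and $\beta$ concentrates at a point. This gives an estimate of the form \eqref{res} at every frequency, and hence (K). The first assertion is proved.

Consider now the operators
\[
\PP(\zeta):\W\to L^2(P)\times\mathcal G,\qquad\PP(\zeta)u=(L_\zeta u,Bu).
\]
They depend affinely on $\zeta$. Under (K) they are bounded below, locally uniformly in $\zeta$, by \eqref{res}.

(b)$\Rightarrow$(a). Let $\zeta$ be the frequency in (D). The right inverses of Lemma \ref{lem-dual} at regular frequencies near $\zeta$ are uniformly bounded. By a Neumann series, $L_\zeta:\W\to L^2(P)$ is onto. The range of $\PP(\zeta)$ is closed, so by (D) it contains $\{0\}\times\mathcal G$. Thus $\PP(\zeta)$ is bijective. The set of frequencies is connected, and the method of continuity shows that $\PP$ is bijective at every frequency. Its inverse is continuous in $\zeta$ and holomorphic in $s$. The solution of \eqref{bvp} is given by $\hat u=\PP^{-1}(\hat f,\hat g)$, and it is unique by \eqref{max}.

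(a)$\Rightarrow$(c). We already have (K). If a vector $e$ is not in the range of $\PP(\zeta_0)$, then by the lower bound it is not in the range of $\PP(\zeta)$ for $\zeta$ near $\zeta_0$. Data whose transform is $\beta e$, with $\beta\neq0$ supported near $\zeta_0$, would then admit no solution. So every $\PP(\zeta)$ is onto.

Let $v\in\M_\zeta^\sharp$ and $g\in L^2(\partial P)$. Solve $L_\zeta u=0$, $Bu=Bg$. Then $[u,v]=0$ by \eqref{green}. On $F_j$ the function $g-u$ takes its values in $\ker B_j$, so $A(n_j)(g-u)$ is orthogonal to $\ker B_j^\sharp$. Hence, by \eqref{res},
\[
|[g,v]|=|[g-u,v]|\le C\|g-u\|_\partial\,\|B^\sharp v\|_\partial\le C\|g\|_\partial\,\|B^\sharp v\|_\partial .
\]
As $g$ is arbitrary, this is (K) for the adjoint problem.

(c)$\Rightarrow$(b). Let $\zeta$ be regular and let $e\in\mathcal G$ be orthogonal to $B\M_\zeta$. Define $h$ by $A(n)^*h=B^*e$. Then $B^\sharp h=0$, and $[u,h]=0$ for all $u\in\M_\zeta$. By Lemma \ref{lem-range}, $h$ is the trace of a solution of $L_\zeta^*v=0$. Lemma \ref{lem-dual} and (K) for the adjoint problem give $h=0$. Since the $B_j$ are surjective, $e=0$. This proves (D).
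\end{proof}

\begin{remark}
1) The proof of \eqref{res} treats each frequency separately. If (K) holds only with the constant $K(\lambda/\gamma)^\nu$, $\nu>0$, then \eqref{res} holds with this constant in place of $K$. So the modes also determine the loss of derivatives in the a priori estimate.

\smallskip
2) Condition (D) cannot be replaced by counting the boundary conditions on each face. The following example is of the type found in \cite{Os2}. In the quarter plane consider
\[
\partial_tu+\partial_1u-2\partial_2u=0,\qquad\partial_tv-\partial_1v+\partial_2v=0,
\]
with $u-\alpha v=g_1$ on $\{x_1=0\}$ and $v-u=g_2$ on $\{x_2=0\}$. Each half-plane problem is strongly well posed. At the frequency $s$, the problem is equivalent to the following equation for $\psi=u(0,\cdot)$:
\[
(I-T)\psi=g_1+\alpha e^{-sx}g_2,\qquad T\psi(x)=\alpha e^{-2sx}\psi(2x).
\]
Here $\|T\|=\varrho:=|\alpha|/\sqrt2$, so the problem is strongly well posed if $\varrho<1$. Let $\varrho>1$ and define $x_0$ by $e^{-2\gamma x_0}=\varrho^{-1/2}$. Then
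\[
(\sqrt\varrho-1)\,\|\psi\|_{L^2(0,2x_0)}\le\|(I-T)\psi\|_{L^2(0,x_0)} .
\]
On $L^2(a,\infty)$ with $a\ge x_0$ we have $\|T^k\|\le\varrho^{\,k-(2^k-1)/2}$, so $I-T$ is invertible there, uniformly in $s$. Thus (K) holds. But the same two facts show that $\psi=0$ whenever $(I-T)\psi$ is supported in $[x_0,2x_0]$. So $I-T$ is not onto, and (D) fails.

\smallskip
3) If $P$ is a cone, then by scaling (K) does not depend on $\gamma_0$. If $P$ is bounded, the problem is strongly well posed for some $\gamma_0$ if and only if it is so in the tangent cone at each vertex. Indeed, \eqref{res} in these cones gives \eqref{res} in $P$ by a partition of unity, the commutator terms being absorbed for large $\gamma$. Conversely, \eqref{res} in $P$ gives \eqref{res} in each cone, by dilating functions with compact support. The same holds for the adjoint problem, and we apply (c).
\end{remark}

\section{$L^\infty(L^2)$-estimates}

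The trace estimate also controls the energy at each time. No boundary condition is involved in the following statement.

\begin{proposition}\label{prop-time}
Suppose (H1) and (H2), and let $\gamma>0$. If $u$, $Lu$ and the trace of $u$ are in $L^2_\gamma$, then $u\in C(\R,L^2(\Omega))$ and
\[
\sup_{t\in\R}e^{-2\gamma t}\|u(t)\|^2+\gamma\|u\|_\gamma^2\le C\Big(\frac1\gamma\|Lu\|_\gamma^2+\|u\|_{\gamma,\partial}^2\Big).
\]
\end{proposition}

\begin{proof}
The bound for $\gamma\|u\|_\gamma^2$ follows from \eqref{energy}. Suppose first that the Fourier transform of $e^{-\gamma t}u$ in $(t,y)$ has bounded support. Let $U$ be the extension of $u$ by zero and $V_\eps=\varphi(\eps D_x)S(D_x,D_y)U$, with $\varphi(\xi)=e^{-|\xi|^2}$. By (H1),
\[
\frac d{dt}(U,V_\eps)=2\re(Lu,V_\eps)+2\re[u,V_\eps],
\]
where the brackets now include the integration in $y$. We multiply by $e^{-2\gamma t}$ and integrate from $-\infty$. Since $(U,V_\eps)\ge0$, we get
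\[
e^{-2\gamma t}\big(U(t),V_\eps(t)\big)\le C\|Lu\|_\gamma\|u\|_\gamma+C\|u\|_{\gamma,\partial}\|V_\eps\|_{\gamma,\partial}.
\]
For small $\eps$, Lemma \ref{lem-trace} applies at all the frequencies present in $u$. It gives $\|V_\eps\|_{\gamma,\partial}\le C(\gamma^{-1/2}\|Lu\|_\gamma+\|u\|_{\gamma,\partial})$. The estimate follows as $\eps\to0$.

In the general case we truncate the Fourier transform to large balls. By the case just treated, these approximations converge in $L^2(\Omega)$, locally uniformly in $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sg}]
A solution with $u_0=0$, extended by zero for $t<0$, solves \eqref{bvp} on the whole line. This gives uniqueness.

Suppose next that $u_0=0$, and extend $f$ and $g$ by zero. The function $\PP^{-1}(\hat f,\hat g)$ is holomorphic for $\re s>\gamma$, and by \eqref{res} its $L^2$ norms on vertical lines are bounded. By the Paley--Wiener theorem the solution of \eqref{bvp} vanishes for $t<0$. Proposition \ref{prop-time} and \eqref{max} give the result in this case.

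By linearity and density it remains to prove the estimate when $f=0$, $g=0$ and $u_0\in C_c^\infty(\Omega)$. Subtracting $\chi(t)u_0$, where $\chi\in C_c^\infty(\R)$ and $\chi(0)=1$, we see that a solution $u$ exists. By uniqueness it is the same for all $\gamma>\gamma_0$. We extend it by zero for $t<0$. Its transform satisfies $\PP(\zeta)\hat u=(\hat u_0(\eta),0)$.

The adjoint problem satisfies (c), so it is strongly well posed. Reversing time, for $f'$ and $h$ in $L^2_{-\gamma}$ we can solve
\[
-\partial_tv-\sum_kA_k^*\partial_kv=f',\qquad B^\sharp v=B^\sharp h .
\]
By Proposition \ref{prop-time} and \eqref{max},
\[
\|v(0)\|^2\le C\Big(\frac1\gamma\|f'\|_{-\gamma}^2+\|h\|_{-\gamma,\partial}^2\Big).
\]
Take $f'$ and $h$ whose transforms have bounded support; such data are dense. We write \eqref{green} at each frequency and integrate. Since $Bu=0$ and $B^\sharp(v-h)=0$, we obtain
\[
(u_0,v(0))+\int[u,h]\,dt=\int(u,f')\,dt .
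\]
By duality,
\begin{equation}\label{adm}
\gamma\|u\|_\gamma^2+\|u\|_{\gamma,\partial}^2\le C\|u_0\|^2\qquad\text{for all }\gamma>\gamma_0 .
\end{equation}

Finally let $T>0$, $\gamma'=\gamma+1/T$ and $\theta(t)=\min(t/T,1)$ for $t\geq 0$. Then $L(\theta u)=\theta'u$ on the whole line, and $|\theta'|\le\gamma'$. Proposition \ref{prop-time} and \eqref{adm}, both with $\gamma'$ in place of $\gamma$, give $e^{-2\gamma'T}\|u(T)\|^2\le C\|u_0\|^2$. Since $\gamma'T=\gamma T+1$, the proof is complete.
\end{proof}

\section{Two classes of well posed corner problems}

We first prove Theorem \ref{thm-flat}. We need Kreiss' symmetrizer, whose construction is the main step in the proof of Theorem \ref{thm-K}; see \cite{Kr,Me00} and \cite[Chapter 5]{BS}.

\begin{theorem}\label{thm-R}
Let $L$ be as in Theorem \ref{thm-K} and let $B$ satisfy the uniform Kreiss--Lopatinskii condition. There is a Hermitian matrix function $R(s,\omega)$, smooth and homogeneous of degree $0$ on $\{\re s\ge0,\ (s,\omega)\ne0\}$, such that
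\[
\re\langle RGw,w\rangle\ge0\quad\text{and}\quad\langle Rw,w\rangle\ge c|w|^2-C|Bw|^2,\qquad w\in\C^N .
\]
\end{theorem}

We cannot simply flatten the boundary, since this produces discontinuous coefficients. Instead we compare a sum of modes with the solution of a scalar transport equation having the same source on the boundary.

\begin{proof}[Proof of Theorem \ref{thm-flat}]
Write $h(x')=\max_j(l_j\cdot x'+c_j)$ with distinct $l_j$. We may assume $|l_j|\le1$. Let $P=\{x_1>\delta h(x')\}$. For small $\delta$, (H2) holds. The constants below do not depend on $\delta$.

Fix $\zeta$, and write $G(\xi')$ and $R(\xi')$ for $G(s,\xi',\eta)$ and $R(s,\xi',\eta)$. Let $u\in\M_\zeta$ and let $U$ be its extension by zero. Then
\[
(\partial_1-G(D'))U=H:=v(x')\,\partial_1\one_P,
\]
where
\begin{equation}\label{v}
v(x')=\big(I-\delta A_1^{-1}A(0,\nabla h(x'),0)\big)\,u(\delta h(x'),x').
\end{equation}
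For $0<\mu\le\lambda$ the function $W=v(x')e^{-\mu(x_1-\delta h(x'))}\one_P$ is in $L^2$ and solves $(\partial_1+\mu)W=H$. Take $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and put
\[
b_\eps(\xi)=\chi\big(\eps\Lambda(\xi')\big)\,\chi\Big(\frac{4\delta\xi_1}{\Lambda(\xi')}\Big)\,R(\xi').
\]
For $\eps>0$ this symbol has compact support. By Theorem \ref{thm-R} and the two equations above,
\begin{equation}\label{two}
\re(H,b_\eps(D)U)\le0,\qquad\re(H,b_\eps(D)W)=\mu\,(b_\eps(D)W,W).
\end{equation}
We claim that, uniformly in $\eps$ and $\mu$,
\begin{equation}\label{claim}
\|b_\eps(D)(W-U)\|_\partial\le C\delta^{1/2}\|v\| .
\end{equation}

To prove this on the face $F_j$, use the coordinates $X_1=x_1-\delta(l_j\cdot x'+c_j)$, $X'=x'$. Then $F_j\subset\{X_1=0\}$ and $P\subset\{X_1>0\}$. The dual variables satisfy $\xi_1=\Xi_1$ and $\xi'=\Xi'-\delta\Xi_1l_j$. On the support of $b_\eps$ we have $\delta|\Xi_1|\le\Lambda(\xi')/2$, and so $\frac23\le\Lambda(\xi')/\Lambda(\Xi')\le2$. Consequently, for fixed $\Xi'$,
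\[
b_\eps=\beta\big(\delta\Xi_1/\Lambda(\Xi')\big),
\]
where $\beta$ is supported in $[-1,1]$ and each of its derivatives is bounded uniformly in all parameters.

Let $w$, $\tilde w$ and $\phi$ be the Fourier transforms of $U$, $W$ and $H$ in $X'$, taken at $\Xi'$. We dilate $X_1$ so that $\Lambda(\Xi')=1$. The functions $w$ and $\tilde w$ vanish on $(-\infty,0)$ and satisfy
\[
w'+Mw=E\phi,\qquad\tilde w'+\tilde\mu\tilde w=\phi,
\]
with $|M|\le C$, $0<\tilde\mu\le1$ and $E=(I-\delta A_1^{-1}A(0,l_j,0))^{-1}=I+O(\delta)$. The transform of the trace in \eqref{claim} is $\int_0^\infty k\,(\tilde w-w)\,dX_1$, where
\[
|k(X_1)|\le C\delta^{-1}(1+X_1/\delta)^{-N-2}.
\]
On $(0,1)$, Duhamel's formula gives $|\tilde w-w|\le C(\delta+X_1)\,|\phi|([0,1])$. So this interval contributes at most $C\delta\,|\phi|([0,1])$. On $(1,\infty)$ we have $|k|\le C\delta(1+X_1)^{-N-1}$, and we apply Lemma \ref{lem-ode} to $w$ and to $\tilde w$ separately. Undoing the dilation, we find that the transform of the trace is bounded by
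\[
C\delta\int\frac{d|\phi|(X_1)}{1+\Lambda(\Xi')X_1}.
\]
We now repeat the proof of Lemma \ref{lem-slice}. For a face $F_i$ with $i\ne j$, the slope in \eqref{tilt} is $|\alpha|=(\delta|l_i-l_j|)^{-1}$. So the $L^2(d\Xi')$ norm of the last expression is at most $C\delta\cdot\delta^{-1/2}\|v\|$. This proves \eqref{claim}.

From \eqref{two} and \eqref{claim} we obtain, as $\eps\to0$,
\begin{equation}\label{mu}
\mu\,(b_0(D)W,W)\le C\delta^{1/2}\|v\|^2 .
\end{equation}
Next we let $\mu\to0$. Where $b_0\ne R$ we have $|\xi_1|\ge\Lambda(\xi')/(4\delta)$, so $|\hat W|\le C|\hat H|/(\lambda+|\xi|)$ there. This bound is square integrable and independent of $\mu$. Hence $b_0$ may be replaced by $R$ in the limit of \eqref{mu}. Moreover, by continuity of translations and dominated convergence,
\[
W(t/\mu,x')\to v(x')\,e^{-t}\one_{\{t>0\}}\quad\text{in }L^2(dt\,dx').
\]
Thus $\mu(R(D')W,W)\to\frac12(R(D')v,v)$. By Theorem \ref{thm-R},
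\[
c\|v\|^2\le C\|Bv\|^2+C\delta^{1/2}\|v\|^2 ,
\]
where $B$ is the matrix of the half-space problem. In view of \eqref{v} and $|B_j-B|\le\delta_0$, this gives (K) when $\delta_0$ is small.

The adjoint half-space problem is strongly well posed by Theorem \ref{thm-main}. So it satisfies the uniform Kreiss--Lopatinskii condition. The matrices $B_j^\sharp$ can be chosen as close to $B^\sharp$ as we wish by decreasing $\delta_0$. The argument above then gives (K) for the adjoint problem, and assertion (c) of Theorem \ref{thm-main} holds.
\end{proof}

The second class has no restriction on the angles.

\begin{proposition}\label{prop-diss}
Let $A_1^0,\dots,A_d^0$ be real symmetric matrices which satisfy (H2) and such that $A^0(\xi)$ has simple eigenvalues for $\xi\in\R^d\setminus\{0\}$. Suppose that, for each $j$, $\ker B_j$ is a maximal subspace on which $A^0(n_j)$ is negative definite. Then \eqref{bvp} is strongly well posed, with $\gamma_0=0$, for all real matrices $A_k$ sufficiently close to $A_k^0$.
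\end{proposition}

\begin{proof}
The eigenvalues of $A(\xi)$ remain real and simple. The symmetrizer $S=\sum_k\Pi_k^*\Pi_k$ is even, and $\|S-I\|_*\to0$ as $A\to A^0$.

Let $u\in\M_\zeta$. By \eqref{balance}, $\re[u,V_\eps]\ge0$, where
\[
V_\eps=\varphi(\eps D)U+\varphi(\eps D)(S(D,\eta)-I)U .
\]
The first term is uniformly bounded and tends to $u/2$ in the interior of each face, and $u$ is integrable on $\partial P$. The second term is estimated by Lemma \ref{lem-trace}. Hence
\[
\re[u,u]\ge-C\|S-I\|_*\|u\|_\partial^2 .
\]
On the other hand, $\re\langle A(n_j)w,w\rangle\le-c|w|^2+C|B_jw|^2$ for $A$ near $A^0$. These two inequalities give (K).

By maximality, $-A^0(n_j)$ is negative definite on $(A^0(n_j)\ker B_j)^\perp$. So the same argument applies to the adjoint problem, and we conclude by Theorem \ref{thm-main}.
\end{proof}

\begin{remark}
The systems of Proposition \ref{prop-diss} need not have a constant symmetrizer. For $d=2$, the real pairs $(A_1,A_2)$ which have one depend on at most $\frac32N(N+1)-1$ parameters. This is less than $2N^2$ as soon as $N\ge3$.
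\end{remark}

\end{document}
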